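\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Aut}{\operatorname{Aut}}

\title[Caustics and Power Laws for Multi-Matrix Models]{Caustics and Power Laws in the Genus Expansion of Multi-Matrix Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For one Hermitian matrix, the coefficients $e_g$ of the genus expansion all become singular at a single caustic, to an order linear in the genus. We prove that this picture does not depend on exact solvability. For any number of matrices, and any self-adjoint interaction with non-negative coefficients and terms of degree at least three, the series $e_g$ with $g\geq 1$ have a common radius of convergence $s_c$, and
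$$
e_g(s)\leq C^g\,(2g)!\,(1-s/s_c)^{-150g}\qquad (0<s<s_c).
$$
Each handle raises the string susceptibility exponent $\gamma_g$ by at least $3/2$, and $\gamma_g/g$ has a finite limit. Every such model therefore has a double-scaling exponent. When $\gamma_0\geq 0$, the regime expected for central charge at least one, the Knizhnik--Polyakov--Zamolodchikov genus formula holds as an inequality. The caustic is located by the planar two-point functions, and can come strictly before the first singularity of $e_0$. The main tool is a reflection positivity bound for a dissection of maps along a random spanning tree.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the singular behavior of the coefficients in the formal expansion
\begin{equation}\label{genus}
\log \mathbb{E}\,\exp\big(Ns\Tr U\big)=N^2e_0(s)+e_1(s)+\frac{1}{N^2}e_2(s)+\cdots,
\end{equation}
where $U$ is a polynomial in several independent Gaussian $N\times N$ matrices. The coefficient $e_g$ enumerates colored maps of genus $g$. In physical terms it is the partition function of two-dimensional gravity coupled to the matter system described by $U$.

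For one matrix and $U=X^{2\nu}$, Ercolani \cite{Er} proved that $e_g$, for $g\geq2$, is a rational function of the planar two-legged series $z_0(s)$. Its only pole lies at the {\it caustic} $s_c$, where $z_0$ has a square-root singularity. The two-legged series of genus $g$ blows up there like $(s_c-s)^{-(5g-1)/2}$. Thus the location of the singularity is independent of $g$, and its order is linear in $g$. These two facts are what make a double-scaling limit possible.

With several matrices there is in general no spectral curve, no Toda lattice and no formula for $e_0$. We show that the common caustic, and power laws of order proportional to the genus, are nevertheless present whenever $U$ is self-adjoint with non-negative coefficients.

\subsection{Partition Functions for Several Matrices}\label{model}
Let $\A$ be a finite set of {\it colors} with an involution $a\mapsto\bar a$. The matrices $X_a$ satisfy $X_{\bar a}=X_a^*$ and have density proportional to $\exp(-\frac N2\sum_a\Tr X_aX_{\bar a})$. Both Hermitian and complex matrices are thus allowed. For a word $w=a_1\cdots a_d$ put $X_w=X_{a_1}\cdots X_{a_d}$ and $w^*=\bar a_d\cdots\bar a_1$. We consider
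\begin{equation}\label{hyp}
U=\sum_{3\leq|w|\leq D}\frac{c_w}{|w|}X_w,\qquad c_w\geq 0,\qquad c_{w^*}=c_w,
\end{equation}
where $c_w$ is invariant under cyclic rotation of $w$ and $U\neq0$. These are the only hypotheses. We discard any color that appears in no word with $c_w>0$.

A {\it map} will be a connected oriented ribbon graph with colored half-edges, the two halves of an edge having conjugate colors. Its weight $\wt(M)$ is the product, over its vertices, of the coefficients $c_w$ of the words read around them. Only maps of positive weight are considered. The {\it size} of $M$ is its number of vertices, and $[M]=\wt(M)/|\Aut M|$. Wick's formula gives
$$
e_g(s)=\sum_{n\geq1}\kappa_g(n)s^n,\qquad \kappa_g(n)=\sum_{M\text{ of genus }g\text{ and size }n}[M].
$$
All of our statements concern these power series.

\begin{remark}\label{potts}
Take self-conjugate colors $0,1,\dots,q$ and $c_{xyz}=\sum_{i=1}^qB_{ix}B_{iy}B_{iz}$, where $B_{i0}=1$ and $B_{ix}=\sqrt v\,\delta_{ix}$ for $x\geq1$. Since $\sum_xB_{ix}B_{jx}=1+v\delta_{ij}$, this is the ferromagnetic $q$-state Potts model on cubic maps. Products of color sets give any number of Ising or Potts models on the same map, and so the usual lattice models of large central charge. The Eguchi--Kawai model of lattice surfaces \cite{EK} also has the form (\ref{hyp}). $\Box$
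\end{remark}

\subsection{Statement of Results}

\subsubsection{Background for the First Main Result}
The behavior of $e_g$ at its singularity is known for solvable models. These include pure maps \cite{BC,Er}, models governed by topological recursion \cite{EO}, and the Ising model, for which see \cite{DHL}. The general results that we know of are of two kinds. At small coupling, with suitable convexity or a cutoff, (\ref{genus}) is the asymptotic expansion of a convergent integral \cite{MS,PS}. Also, bounding each weight by an exponential gives $\kappa_g(n)\leq C^{n+g}(2g)!$, as in \cite{GLM}, and hence a small common disc of convergence. Neither kind reaches the singularity. For particular random surface models, the dependence of the exponential growth rate on the genus is discussed in \cite{ADJ}.

\subsubsection{Statement of the First Main Result}
\begin{thm}\label{upper}
For every model (\ref{hyp}), the series $e_g$ with $g\geq1$ have the same radius of convergence $s_c\in(0,\infty)$. There is a constant $C$ such that, for all $g,n\geq1$ and $0<s<s_c$,
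\begin{align}
\kappa_g(n)&\leq C^g\,(2g)!\,(1+n/g)^{150g}\,s_c^{-n},\label{up1}\\
e_g(s)&\leq C^g\,(2g)!\,(1-s/s_c)^{-150g}.\label{up2}
\end{align}
For each such $s$ there is $c(s)>0$ with $e_g(s)\geq c(s)^g(2g)!$ for all $g\geq1$.
\end{thm}

The exponent is independent of the number of matrices, the degree and the couplings. In particular, the $(2g)!$ growth predicted by Shenker \cite{Sh} holds all the way up to the caustic, and the radius of convergence of the Borel transform in $1/N$ shrinks at most polynomially there.

\subsubsection{Background for the Second Main Result}
Put $a_g(n)=\kappa_g(n)s_c^n$. One expects $a_g(n)\approx n^{\gamma_g-3}$, and we define the {\it string susceptibility exponents} accordingly:
\begin{equation}\label{gamma}
\gamma_g=2+\limsup_{n\to\infty}\frac{\log\sum_{n\leq j<2n}a_g(j)}{\log n},\qquad \gamma^+=\max(\gamma_0,0).
\end{equation}
The value $\gamma_0=-\infty$ is permitted. For unitary matter of central charge at most one, Liouville theory \cite{KPZ,Da,DK} predicts
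\begin{equation}\label{kpz}
\gamma_g=\gamma_0+(2-\gamma_0)g.
\end{equation}
The one-matrix case has $\gamma_0=-1/2$. Branched polymers satisfy the same formula with $\gamma_0=1/2$ \cite{JK}. Jain and Mathur \cite{JM} derived (\ref{kpz}) from a scaling ansatz by counting necks, and pointed out that linear growth is what the double-scaling limit requires.

\subsubsection{Statement of the Second Main Result}
\begin{thm}\label{exponents}
For every model (\ref{hyp}) the following hold.
\begin{enumerate}
\item[(i)] $\gamma_g$ is finite for $g\geq1$, and $\gamma_{g+1}\geq\gamma_g+2-\gamma^+\geq\gamma_g+\frac32$ for $g\geq0$.
\item[(ii)] The limit $\sigma=\lim_{g\to\infty}\gamma_g/g$ exists, $\frac32\leq 2-\gamma^+\leq\sigma\leq150$, and
\begin{equation}\label{sandwich}
\gamma_0+(2-\gamma^+)g\;\leq\;\gamma_g\;\leq\;\gamma^++\sigma g\qquad(g\geq1).
\end{equation}
\item[(iii)] There is $B$, depending only on $D$, such that for each $g\geq1$ and all $s<s_c$ sufficiently close to $s_c$,
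$$
e_g(s)\geq(1-s/s_c)^{B-3g/2}.
$$
\end{enumerate}
\end{thm}

If $\gamma_0\geq0$, the left side of (\ref{sandwich}) is the value (\ref{kpz}). In that case (\ref{kpz}) holds in every genus if and only if $\sigma=2-\gamma_0$. We do not prove this equality, and we have not tried to optimize the constant $150$.

\subsubsection{Relation with the Planar Theory}
For non-empty words $u,v$, let $z_{u,v}(s)$ count planar maps having two extra vertices of weight one, which spell $u$ and $v$ from distinguished half-edges. The variable $s$ marks the ordinary vertices. This is the leading term of the joint cumulant of $\Tr X_u$ and $\Tr X_v$. For one matrix and one-letter words it is the series $z_0$ of \cite{Er}.

\begin{thm}\label{location}
The caustic $s_c$ is the infimum of the radii of convergence of the series $z_{u,v}$. The radius $s_0$ of $e_0$ satisfies $s_0\geq s_c$, and strict inequality occurs for some models. Equality holds if, for every color, there is a connected planar diagram of positive weight whose only unpaired half-edge has that color.
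\end{thm}

The last condition holds for the Potts models of Remark \ref{potts} and their products, since $c_{a00}>0$.

\subsection{Outline}
Section \ref{background} sets up two elementary surgeries on maps. Section \ref{main} proves the basic inequality, which bounds maps of any genus by spheres and tori, and deduces (\ref{up1}) and (\ref{up2}). Theorems \ref{exponents} and \ref{location} are proved in Section \ref{applications}. The factorial lower bound in Theorem \ref{upper} is proved in Appendix \ref{factorial}.

\section{Background on Diagrams and Surgery}\label{background}

\subsection{Diagrams and Notation}
A {\it diagram} is defined like a map, except that it may be disconnected and may have unpaired half-edges, called {\it legs}. Given a diagram $P$, replace each vertex of valence $d$ by an oriented $d$-gon with one side for each half-edge, and glue the sides that form an edge. The result is a compact oriented surface $\Sigma(P)$, whose boundary circles are made up of the legs. The sides form a graph $P^*$, with one edge for each edge or leg of $P$. For a map this is the dual graph.

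The {\it mirror image} of $P$ is obtained by reversing all cyclic orders and conjugating all colors. By (\ref{hyp}) it has the same weight as $P$.

Maps with extra markings are counted with the reciprocal of the order of their automorphism group. Equivalently, we sum $[M]$ times the number of markings of $M$. The letters $C$ and $c$ denote positive constants that depend only on the model, unless we say otherwise. In a fixed genus the number of maps grows at most exponentially \cite{BC}, so $e_g$ has a radius of convergence $s_g>0$. We {\it define} $s_c=s_1$.

\subsection{Necks}\label{necks}
Let $\{h,h'\}$ and $\{k,k'\}$ be distinct edges, with $h$ and $k$ of the same color. To {\it switch} $h$ and $k$ is to replace these edges by $\{h,k'\}$ and $\{k,h'\}$. This preserves the weight and multiplies the face permutation by $(h\,k)(h'\,k')$. Suppose that the two faces along $\{k,k'\}$ are distinct and that neither is incident to $\{h,h'\}$. Then each transposition merges two cycles, so the number of faces drops by two.

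For each color $a$, fix a word $w$ of length $d$ that begins with $a$ and has $c_w>0$. Join a vertex $w$ to its mirror image by $d$ parallel edges $E_1,\dots,E_d$. This planar map is a {\it melon}. Let $f_i$ be its face between $E_i$ and $E_{i+1}$, with indices modulo $d$. Cutting $E_2$ in $j$ melons and joining them in a ring gives a planar map of weight $c_w^{2j}$, so $s_0<\infty$.

Now take three melons: left, middle and right. Switch corresponding halves of $E_2$ in the left and middle melons, and of $E_d$ in the middle and right melons. Call the resulting planar map $\Theta_a$. Let $k_1,k_2,k_3$ be the halves of $E_1$ at the vertex $w$ in the left, right and middle melon respectively. All three have color $a$. Because $d\geq3$, the following hold.
\begin{itemize}
\item $\Theta_a$ stays connected when the edges of $k_1,k_2,k_3$ are cut.
\item The edges of $k_1$ and $k_2$ border four distinct faces. These are $f_d$ of the left melon, $f_1$ of the right melon, the merged face $f_1$ and the merged face $f_d$.
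\end{itemize}

Let $M$ be a disjoint union of maps, and let $h_1,h_2$ be half-edges of color $a$ on different edges. We {\it insert a neck} by switching $h_i$ with $k_i$, for $i=1,2$, in $M\sqcup\Theta_a$. This adds six vertices, connects the components of $h_1$ and $h_2$, and lowers the Euler characteristic of $M$ by two.

A {\it neck} of a map is an embedded copy of some $\Theta_a$ with the edges of $k_1,k_2$ cut, whose four legs are attached to vertices outside the copy. It can be removed by undoing the switches. It is {\it essential} unless its removal leaves two components, one of which is planar. Let $X(M)$ be the number of essential necks of $M$. An embedding of a connected diagram is determined by the image of one half-edge, so $X(M)\leq Cn$ in size $n$.

A map of size $n$ has at least $3n/|\A|$ half-edges of some one color. Inserting a neck in a connected map raises the genus by one, and the neck is essential. Hence, for $n\geq|\A|$ and all $g\geq0$,
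\begin{equation}\label{first}
\sum_{M\text{ of genus }g+1\text{ and size }n+6}X(M)\,[M]\;\geq\;c\,n^2\kappa_g(n).
\end{equation}
In particular
\begin{equation}\label{crude}
\kappa_{g+1}(n+6)\geq c\,\kappa_g(n),\qquad\text{and so}\qquad \infty>s_0\geq s_1\geq s_2\geq\cdots.
\end{equation}

\subsection{The Planar Susceptibility}
The bound $\gamma_0\leq1/2$ goes back to Durhuus, Fr\"ohlich and Jonsson \cite{DFJ}; see also \cite{ADJ}. We include a proof for our class of models.

\begin{lemma}\label{dfj}
We have $e_0''(s)\leq C(s_0-s)^{-1/2}$ for $0<s<s_0$. Consequently $a_0(n)\leq Cn^{-3/2}$ and $\gamma_0\leq1/2$.
\end{lemma}

{\bf Proof.} Let $R_a(s)$ count planar maps with a marked vertex and a marked half-edge of color $a$. Then $\sum_aR_a\geq s^2e_0''$. Switch the marked half-edges of three such maps with $k_1,k_2,k_3$. The result is connected. It is also planar, because at each step the edge of $k_i$ is not a bridge and so borders two distinct faces. It has three marked vertices, and it contains a connected copy of the cut $\Theta_a$ whose deletion separates them pairwise.

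Two copies with this separating property cannot be vertex-disjoint. If they were, the second would lie in one component of the complement of the first. Two of the marked vertices would lie in other components, and would be joined through the first copy by a path avoiding the second. So the number of such copies is bounded, and $s^6R_a^3\leq Cs^3e_0'''$.

It follows that $e_0'''\geq c\,(e_0'')^3$ on $[s_0/2,s_0)$. Integrating the derivative of $(e_0'')^{-2}$ from $s$ to $s_0$ gives the first claim. The others follow by taking $s=s_0(1-1/n)$ and using $s_c\leq s_0$. $\Box$

\section{Polynomial Bounds in Every Genus}\label{main}

We will cut a map into discs and annuli, and compare each piece with its double. The difficulty is that the cuts are long. Recording them edge by edge would cost far more than a power of $n$. We therefore choose cuts that can be recovered, even after doubling, from three of their edges.

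Give the edges and legs of a connected diagram $P$ independent uniform {\it labels} in $[0,1]$, and let $T(P)$ be the spanning tree of $P^*$ of largest total label. We use only the cycle rule:
\begin{equation}\label{cyclerule}
e\notin T(P)\iff e\text{ has the smallest label on some cycle of }P^*.
\end{equation}
Let $M$ be a labelled map of genus $g\geq1$ and size $n$. The edges outside $T(M)$ form a connected spanning submap $H$ of genus $g$ with one face.

A {\it frame} consists of a connected subgraph $S\subset H$ that contains all cycles of $H$, together with a set $Z$ of vertices of $S$ that includes all those whose degree in $S$ is not two. The vertices of $Z$ are the {\it nodes}. They divide $S$ into $p$ paths, the {\it branches}. Nodes and branches form a one-face map of genus $g$, the {\it scheme}, so $|Z|=p+1-2g$. The {\it minimal} frame is obtained by removing leaves from $H$ until none remain, and taking as nodes the vertices of degree at least three. It has $2g\leq p\leq6g-3$.

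Suppose that a node has the half-edges $x_1,\dots,x_j$ in $S$, in cyclic order. {\it Split} it into $j$ copies, each with the full valence and the colors of the original vertex. The $i$th copy keeps the connections of the half-edges from $x_i$ up to, but not including, $x_{i+1}$. Its other half-edges become {\it idle} legs. If $j=1$ nothing changes. When every node has been split, $H$ falls into $p$ trees, one for each branch. Their sizes satisfy
\begin{equation}\label{sizes}
n_i\leq n+1,\qquad n_1+\cdots+n_p=n+2p-|Z|=n+p+2g-1.
\end{equation}
For $h=0,1$ put $q_h(n)=n^{5/2}a_h(2n)^{1/2}$.

\begin{prop}\label{master}
Fix $g,n\geq1$. Choose a frame for each map of genus $g$ and size $n$ and each ordering of its labels. Then
\begin{equation}\label{masterineq}
a_g(n)\leq\sum_pC^p\,p^{2g}\,(1+n/p)^{4p-3}\sum_{(n_i)}\ \sum_{(h_i)\in\{0,1\}^p}\ \prod_{i=1}^pq_{h_i}(n_i),
\end{equation}
where $p$ and $(n_1,\dots,n_p)$ range over the values that occur, in any order, for the chosen frames. If $g=1$ and the frames are minimal, only terms with $\sum h_i\leq1$ are needed.
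\end{prop}

By (\ref{sizes}), the number of vectors $(n_i)$ is at most $C^p(1+n/p)^{p-1}$.

{\bf Proof (of Theorem \ref{upper}).} We use minimal frames and begin with the torus, for which $p\leq3$. Let $A(x)$ be the maximum of $1$ and the numbers $a_1(n)$ with $n+2\leq x$. Lemma \ref{dfj} gives $q_0(n)\leq Cn^{7/4}$. At most one factor $q_1$ occurs in (\ref{masterineq}), and $2n_i+2\leq2(n+2)$. Hence, for $x\geq1$,
$$
A(x)\leq C\,x^{9}\,x^{2}\,x^{7/2}\,x^{5/2}A(2x)^{1/2}=Cx^{17}A(2x)^{1/2}.
$$
Iterating $J$ times gives
$$
\log A(x)\leq\sum_{j<J}2^{-j}\log\big(C(2^jx)^{17}\big)+2^{-J}\log A(2^Jx).
$$
Since $s_c$ is the radius of convergence of $e_1$, we have $\log A(y)=o(y)$. The last term therefore tends to zero, and
\begin{equation}\label{torus}
a_1(n)\leq Cn^{34},\qquad q_0(n),\,q_1(n)\leq Cn^{20}.
\end{equation}

For general $g$, the inequality of arithmetic and geometric means bounds the product in (\ref{masterineq}) by $C^p(1+n/p)^{20p}$. As $2g\leq p\leq6g-3$, we obtain
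$$
a_g(n)\leq C^g\,(2g)!\,(1+n/g)^{r},\qquad r=25(6g-3).
$$
This proves (\ref{up1}). It also gives $s_g\geq s_c$, so $s_g=s_c$ by (\ref{crude}).

Put $\epsilon=1-s/s_c$. The inequality $y^r\leq(r/\lambda)^re^{\lambda y}$, with $\lambda=\epsilon g/2$, gives $(1+n/g)^r\leq C^g\epsilon^{-r}e^{\epsilon n/2}$. Summing against $(1-\epsilon)^n\leq e^{-\epsilon n}$ yields $e_g(s)\leq C^g(2g)!\,\epsilon^{-r-1}$, which implies (\ref{up2}). The lower bound is proved in Appendix \ref{factorial}. $\Box$

\subsection{Proof of Proposition \ref{master}}

\subsubsection{Doubling a Tile}
A {\it tile} is a connected diagram $P$, with legs numbered $1,\dots,\ell$, for which $\Sigma(P)$ is a disc ($h=0$) or an annulus ($h=1$). Its {\it boundary permutation} $\beta$ sends each leg to the next one on the same boundary circle. A labelling of $P$ is {\it tight} if at most two legs lie outside $T(P)$.

Let $\Omega=\A\times[0,1]$, with the product of counting and Lebesgue measure. For $\xi\in\Omega^\ell$ define
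$$
K_{n,\beta}(\xi)=\sum_P\wt(P)\;\mathbb{P}(\text{the labelling of }P\text{ is tight}).
$$
The sum is over tiles of size $n$ with boundary permutation $\beta$ and with the leg colors given by $\xi$. The leg labels are also given by $\xi$, and the probability refers to the remaining labels.

\begin{lemma}\label{doubling}
If $\beta$ has $h+1$ cycles, then $\|K_{n,\beta}\|_{L^2(\Omega^\ell)}^2\leq2(Dn)^5\kappa_h(2n)$.
\end{lemma}

{\bf Proof.} The squared norm is a sum over pairs $P,P'$ of tiles with the same colors and labels on their legs. Join $P$ to the mirror image of $P'$, leg to corresponding leg. We obtain a map $Q$ of genus $h$ and size $2n$, with $\wt(Q)=\wt(P)\wt(P')$ and with independent uniform labels. It suffices to show that a labelled map $Q$ has at most $2(Dn)^5$ presentations of this kind in which both halves are tight.

Let $\Gamma$ be the {\it seam}, that is, the intersection of the subgraphs $P^*$ and $P'^*$ of $Q^*$. It is a union of disjoint cycles, with $\ell$ edges and $\ell$ vertices. If $P^*$ and $P'^*$ have $v$ and $v'$ vertices, then $T(Q)$ has $v+v'-\ell-1$ edges.

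By (\ref{cyclerule}), an edge of $P^*$ that belongs to $T(Q)$ also belongs to $T(P)$. By tightness, $T(P)$ has at most $(v-1)-(\ell-2)$ edges outside $\Gamma$. The same applies to $P'$. Therefore
$$
|T(Q)\cap\Gamma|\geq(v+v'-\ell-1)-(v-\ell+1)-(v'-\ell+1)=\ell-3.
$$
A cycle modulo two is determined by its edges outside a spanning tree, and $Q$ has at most $Dn$ edges. So there are at most $(Dn)^3$ possibilities for $\Gamma$. The presentation is then fixed by the half-edge that is leg $1$ of $P$ and, for an annulus, by the position of the lowest-numbered leg on the other circle. These contribute at most $2Dn\cdot Dn$ choices. $\Box$

\subsubsection{Cutting a Map into Tiles}
Return to a labelled map $M$ with a frame, and split its nodes. Let $P_i$ consist of the $i$th tree, its idle legs, and all edges of $T(M)$ that have both ends on this tree. An edge of $T(M)$ that joins two different trees is cut into two {\it active} legs, one in each piece. The idle legs receive new independent labels.

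The face of $H$ is a polygon. The edges of $M$ that belong to $T(M)$ are drawn in it as non-crossing chords. Cut the boundary of the polygon each time it leaves a node along an edge of $S$. This produces $2p$ {\it arcs}, two for each branch. An arc follows one side of its branch, goes around the trees attached on that side, and ends with the sector kept by the copy at the end of the branch.

Going once around the $i$th tree, one thus meets its first arc, the idle legs of one copy, its second arc, and the idle legs of the other copy. Call the two places between the arcs the {\it gaps}. In the polygon they correspond to the two intervals, possibly empty, complementary to these arcs.

\begin{lemma}\label{pieces}
Each $\Sigma(P_i)$ is a disc or an annulus, and it is an annulus only if a chord joins its two arcs. The labelling of $P_i$ is almost surely tight.
\end{lemma}

{\bf Proof.} Points on the two arcs have the same cyclic order around the tree as in the polygon. The chords belonging to $P_i$ therefore do not cross, and $P_i$ is planar. Its faces are the regions into which these chords divide the face of the tree.

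An idle leg lies in a gap. An active leg is the beginning of a chord that ends in one of the two complementary intervals and crosses no other chord. It therefore lies in the region containing the corresponding gap. So at most two faces contain legs, and there are two only if a chord separates the gaps. Some face does contain a leg, because a branch of a scheme of positive genus cannot have two ends of degree one. This proves the first assertion.

Let $P_i^\circ$ be the graph $P_i^*$ with the idle legs deleted. Sending each polygon of $\Sigma(P_i)$ to its original in $\Sigma(M)$ induces a graph morphism $P_i^\circ\to M^*$ that is injective on edges. Suppose that an active leg had the smallest label on a cycle of $P_i^\circ$. The image of that cycle is a closed walk without repeated edges, and so contains a cycle through the corresponding edge of $T(M)$. This contradicts (\ref{cyclerule}). Thus all active legs lie in the maximal spanning forest of $P_i^\circ$.

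The idle legs of one copy are consecutive. They form a path in $P_i^*$ whose inner vertices meet no other edge. Adding such a path to a graph increases the number of independent cycles by at most one. By (\ref{cyclerule}), at most one further edge then falls outside the maximal spanning forest. There are at most two such paths, so at most two legs lie outside $T(P_i)$. $\Box$

For a minimal frame on the torus, the polygon of the scheme is $xyx^{-1}y^{-1}$ or $xyzx^{-1}y^{-1}z^{-1}$. In both cases, a chord between the two arcs of one branch crosses any chord between the two arcs of another. So at most one piece is an annulus.

\subsubsection{Summation over Patterns}
Root the scheme in any way. This orders the arcs and the branches. Number the legs of each $P_i$ around its tree, starting with its first arc. The {\it pattern} of the dissection consists of
\begin{enumerate}
\item[(a)] the rooted scheme;
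\item[(b)] the number of active legs on each arc, and their pairing;
\item[(c)] the number of idle legs in each gap;
\item[(d)] the sizes $n_i$ and the types $h_i\in\{0,1\}$ of the tiles.
\end{enumerate}
The pattern determines each boundary permutation $\beta_i$. For a disc, the legs are in their order around the tree. For an annulus, each gap has its own circle. This circle carries, in the induced cyclic order, the idle legs of the gap and the active legs whose partners lie in the corresponding interval.

The pattern and the tiles together determine $M$. One joins the active legs, deletes the idle legs, and merges the copies that carried them in the cyclic order given by the scheme. These data therefore come from at most $|\Aut M|$ dissections of a single map $M$. The splitting adds at most $2p$ vertices, and the positive $c_w$ are bounded below, so $\wt(M)\leq C^p\prod_i\wt(P_i)$. We average over the labels, and retain only the condition that all tiles are tight. By Lemma \ref{pieces},
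\begin{equation}\label{network}
\kappa_g(n)\leq\sum_{\text{patterns}}C^p\int\prod_{i=1}^pK_{n_i,\beta_i}.
\end{equation}
There is one variable in $\Omega$ for each idle leg, and one for each pair of active legs, with the color conjugated at one end.

Introduce the constant function $1\in L^2(\Omega)$ as an extra factor for each of the at most $2Dp$ idle legs. Every variable now occurs in exactly two different factors. Such an integral is at most the product of the $L^2$ norms of its factors. This is a case of Finner's inequality \cite{Fi}, and it follows by induction. Indeed, integrating two factors over all their common variables gives a single factor, whose norm is at most the product of theirs by Cauchy--Schwarz. With Lemma \ref{doubling} and (\ref{sizes}), a term of (\ref{network}) multiplied by $s_c^n$ is therefore at most $C^p\prod_iq_{h_i}(n_i)$.

It remains to count (a)--(c). By Harer and Zagier \cite{HZ}, the number of rooted one-face maps of genus $g$ with $p$ edges is
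$$
\frac{(2p)!}{(p+1)!\,(p-2g)!}\,[x^{2g}]\left(\frac{x/2}{\tanh(x/2)}\right)^{p+1}.
$$
Cauchy's estimate on $|x|=1$ bounds this by $C^pp^{2g}$. There are at most $D^{2p}$ choices for (c).

For (b), the pairs of arcs joined by active legs form a non-crossing loopless graph on $2p$ points of a circle. This graph is contained in one of at most $4^{2p}$ triangulations of a $2p$-gon, each having $4p-3$ sides and diagonals. The non-crossing pairing is determined by the number of chords along each side and diagonal. These numbers add up to at most $Dn$, so they can be chosen in at most
$$
\binom{Dn+4p-3}{4p-3}\leq C^p(1+n/p)^{4p-3}
$$
ways. This proves (\ref{masterineq}). $\Box$

\section{Applications}\label{applications}

\subsection{A Polynomial Lower Bound at Every Scale}
We first apply Proposition \ref{master} to frames with many nodes.

\begin{lemma}\label{lower}
For every sufficiently large integer $m$ there is $n\in[m/3,13Dm]$ with $a_1(n)\geq c\,m^{-1800D}$.
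\end{lemma}

{\bf Proof.} Consider a labelled torus of size $n\geq3m$, and root a spanning tree of $H$. Repeatedly select a vertex, farthest from the root, whose subtree has at least $m$ vertices, and discard that subtree. The selected vertices form a set $Z_0$ with $|Z_0|\leq n/m$. Since $H$ has only two edges outside the tree, every component of $H-Z_0$ has fewer than $3m$ vertices.

Let $S$ be the smallest connected subgraph containing $Z_0$ and the cycles of $H$. Let $Z$ consist of $Z_0$ and the vertices of degree at least three in $S$. All leaves of $S$ lie in $Z_0$, and $\sum_{v\in S}(\deg_Sv-2)=2$. Hence $p=|Z|+1\leq2|Z_0|+3\leq3n/m$.

Each tile consists of two copies of nodes and at most $2D-1$ components of $H-Z$, so $n_i\leq6Dm$. The tiles of size less than $m/6$ have total size at most $n/2$. So at least $n/(12Dm)$ tiles have size at least $m/6$.

Let $\mu$ be the maximum of $a_h(2j)$ over $h\in\{0,1\}$ and $m/6\leq j\leq6Dm$. If $\mu\leq1$, then (\ref{masterineq}), (\ref{torus}) and the monotonicity of $(1+n/p)^p$ in $p$ give
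$$
a_1(n)\leq(Cm^{25})^{3n/m}\,\mu^{n/(24Dm)}.
$$
Now $\limsup a_1(n)^{1/n}=1$, so in every case $\mu\geq c\,m^{-1800D}$. If the maximum is attained with $h=0$, we pass to the torus by (\ref{crude}). $\Box$

\subsection{The Cost of a Handle}
To make use of (\ref{first}) we must control the number of essential necks. This is a rigorous form of the counting of minimal necks in \cite{JM}. The polynomial upper bound is what allows us to pass from moments to a tail estimate.

\begin{lemma}\label{few}
Fix $g\geq1$ and $\delta,L>0$. The sum of $[M]s_c^n$ over maps of genus $g$ and size $n$ with $X(M)>n^{\gamma^++\delta}$ is $O(n^{-L})$.
\end{lemma}

{\bf Proof.} Here constants may depend on $g$ and on the integer $j$ below. Each neck overlaps, or is adjacent to, a bounded number of others. So $M$ has a family of at least $cX(M)$ essential necks that are pairwise disjoint and non-adjacent. Remove them all. Form a connected multigraph $G$ with one vertex for each resulting map and one edge for each neck.

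By the Euler characteristic count of Section \ref{necks}, $g$ is the first Betti number of $G$ plus the sum of the genera of its vertices. No leaf of $G$ is planar, since the necks are essential. It follows that the edges of $G$ can be divided into at most $4g$ paths, possibly closed, whose inner vertices are planar and of degree two. One of these paths has at least $cX(M)$ edges.

Choose $j$ necks on this path, and remove only those from $M$. This leaves $j-1$ planar maps, each with two marked half-edges. It also leaves one or two further maps, of genus at most $g$, with two marked half-edges in all. These data, suitably ordered, determine $M$ and the chosen necks up to a bounded number of choices. With $b_h(s)=\sum_nn^2\kappa_h(n)s^n$ we conclude that
$$
\sum_{M\text{ of genus }g\text{ and size }n}\binom{\lceil cX(M)\rceil}{j}[M]\,s^n\;\leq\;C\,b_0(s)^{j-1}\Big(1+\sum_{h\leq g}b_h(s)\Big)^2.
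$$
Take $s=s_c(1-1/n)$. Then $b_0(s)\leq n^{\gamma^++o(1)}$ by (\ref{gamma}). By (\ref{up1}) and Lemma \ref{dfj}, the last factor is $O(n^{L_g})$ with $L_g$ independent of $j$. The sum in the statement is thus at most $n^{L_g-j\delta+o(1)}$, and $j$ is arbitrary. $\Box$

{\bf Proof (of Theorem \ref{exponents}).} Combine (\ref{first}), Lemma \ref{few} and the bound $X(M)\leq Cn$. For fixed $g\geq0$ and $\delta,L>0$, and for all large $n$, this gives
\begin{equation}\label{handle}
a_{g+1}(n+6)\geq n^{2-\gamma^+-\delta}a_g(n)-n^{-L}.
\end{equation}
Hence $\gamma_{g+1}\geq\gamma_g+2-\gamma^+$, and $\gamma^+\leq1/2$ by Lemma \ref{dfj}. Lemma \ref{lower} gives $\gamma_1>-\infty$, and (\ref{up1}) gives $\gamma_g\leq150g+3$. This proves (i) and the left side of (\ref{sandwich}).

For (iii), let $m=\lceil(1-s/s_c)^{-1}\rceil$ and take $n$ from Lemma \ref{lower}. Applying (\ref{handle}) $g-1$ times gives
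$$
a_g(n+6g-6)\geq m^{\frac32(g-1)-1800D-o(1)}.
$$
The factor $(s/s_c)^{n+6g-6}$ stays bounded below as $s\to s_c$. So (iii) holds with $B=1800D+2$.

For (ii), fix $h\geq1$. Given a color $a$, let $A_j$ be the sum of $[M]s_c^{\mathrm{size}(M)}$ over the maps of genus $jh$ that have size in $[n,\,2jn+6(j-1))$ and at least $n/|\A|$ half-edges of color $a$. For a suitable $a$, and along a suitable sequence of $n$, we have $A_1=n^{\gamma_h-2+o(1)}$.

Join a map counted by $A_j$ to a map counted by $A_1$ with a neck of color $a$. The result is counted by $A_{j+1}$, and the neck is essential. By Lemma \ref{few}, with constants depending on $j$, $h$, $\delta$ and $L$,
$$
c\,n^2A_jA_1\leq Cn^{\gamma^++\delta}A_{j+1}+O(n^{-L}).
$$
Induction on $j$ yields $\gamma_{jh}-\gamma^+\geq j(\gamma_h-\gamma^+)$. Since $\gamma_g$ increases with $g$, we get $\liminf\gamma_g/g\geq(\gamma_h-\gamma^+)/h$ for every $h$. Therefore
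$$
\sigma=\lim_{g\to\infty}\frac{\gamma_g}{g}=\sup_{h\geq1}\frac{\gamma_h-\gamma^+}{h}.
$$
This gives the right side of (\ref{sandwich}). The bounds on $\sigma$ follow from the first paragraph. $\Box$

\subsection{The Double-Scaling Exponent}
When $\gamma_g\geq2$, summation over dyadic ranges of $n$ shows that $\gamma_g-2$ is the upper limit of $\log e_g(s)/\log(s_c-s)^{-1}$ as $s\uparrow s_c$. When $\gamma_g<2$, the function $e_g$ stays bounded. Theorem \ref{exponents}(ii) therefore has the following consequence.

\begin{cor}
Let $s\uparrow s_c$ with $N=(s_c-s)^{-x}$. If $x>\sigma/2$, then $N^{-2g}e_g(s)\to0$ for every $g\geq1$. If $x<\sigma/2$, then $N^{-2g}e_g(s)$ is unbounded for every sufficiently large $g$.
\end{cor}

The combination $N^{2/\sigma}(s_c-s)$ thus takes over the role of the Painlev\'e variable $N^{4/5}(s_c-s)$ of the one-matrix model.

\subsection{The Location of the Caustic}
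\leavevmode

{\bf Proof (of Theorem \ref{location}).} Let $\rho$ be the infimum of the radii of the $z_{u,v}$.

Delete the two extra vertices from a map counted by $z_{u,v}$. Each remaining component is planar, has at most $\ell=|u|+|v|$ legs, and has all its legs in at most two faces. With its legs numbered, it is a tile. Let $A$ be the total weight of the tiles of size $n$ with given leg colors, at most $\ell$ in number, and a given boundary permutation. Doubling, and recording every leg, gives $A^2\leq(2Dn)^\ell\kappa_h(2n)$ with $h\leq1$. So $z_{u,v}$ is dominated by a polynomial in series that converge for $|s|<s_c$. Hence $\rho\geq s_c$.

For the converse we use the fact that a simplicial triangulation of the torus with $v$ vertices has a non-contractible cycle of length $O(\sqrt v)$ \cite{AH,Hu}. Apply it to the second barycentric subdivision of $\Sigma(M)$, where $M$ has genus one and size $n$. Push the cycle onto the sides of the polygons, and extract a simple non-contractible cycle of $M^*$. Its length is $\ell\leq C\sqrt n$. Cutting along it leaves an annulus whose circles spell $u$ and $u^*$, from distinguished legs, for some word $u$ of length $\ell$.

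Let $A_{n,u}$ be the total weight of all such annuli of size $n$. Stack $j\geq2$ of them and close the two ends with extra vertices. The stack can be recovered from the set of inner seam edges and the distinguished legs. Thus
$$
A_{n,u}^j\leq\ell^j\binom{jDn}{(j-1)\ell}\,[s^{jn}]\,z_{u,u^*}(s).
$$
Letting $j\to\infty$ gives $A_{n,u}\leq(Cn)^\ell\rho^{-n}$. Summing over $u$ gives $\kappa_1(n)\leq e^{O(\sqrt n\log n)}\rho^{-n}$, so $s_c\geq\rho$.

We have $s_0\geq s_c$ by (\ref{crude}). Suppose that every color has a connected planar one-legged diagram. Attach a fixed one to each of the $2\ell$ legs of the annulus above. The result is a planar map of size $n+O(\sqrt n)$. The weight has changed by a factor $e^{O(\sqrt n)}$, and $M$ can be recovered from a list of $2\ell$ half-edges. Hence $s_c\geq s_0$.

For strict inequality, take self-conjugate colors $0,1,\dots,q$. Let $c_w=1$ for the rotations of the words $0a0a$ with $1\leq a\leq q$, and $c_w=0$ otherwise. A cycle of color $0$ through $n$ vertices, with a transverse loop at each vertex, has genus one and $q^n$ colorings. So $s_c\leq1/q$.

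On the sphere there are at most $12^n$ four-valent maps of size $n$ \cite{Tu}, and each has at most two choices for the set of edges of color $0$. The other edges form monochromatic closed curves. Each of these crosses the curves of color $0$ a positive even number of times, so there are at most $n/2$ of them. Hence $s_0\geq1/(12\sqrt q)$, which exceeds $1/q$ when $q>144$. $\Box$

\subsection{Relation to Other Enumerative Results}
Several ingredients of the proof are standard. The decomposition by an extremal spanning tree of the dual graph is a tree--cotree decomposition, as in \cite{Ep}. Schemes of one-face maps come from \cite{CMS}. Reflection positivity for random surfaces appears in \cite{DFJ}, and for edge-coloring models in \cite{Sz}. The mechanism of the last example is known in another context: it is the obstruction that leads to a tracelessness condition when the number of Hermitian matrices tends to infinity \cite{AFGLV}. The steps that appear to be new are the stability of the seam under doubling (Lemma \ref{doubling}) and the self-improving inequality for the torus.

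Two questions remain open. The first is the optimal universal upper bound for $\sigma$. The second is whether $\gamma^+$ can be replaced by $\gamma_0$ in Theorem \ref{exponents} when $s_0=s_c$. For $\gamma_0<0$ our necks of bounded length give only the slope $2$. According to \cite{JM}, the remainder of the slope in (\ref{kpz}) comes from necks of macroscopic length.

\appendix
\section{Factorial Growth in the Genus}\label{factorial}

We prove the last assertion of Theorem \ref{upper}. Fix a word $w$ of length $d$ with $c_w>0$. Take $j$ numbered vertices $w$ and $j$ numbered mirror images. For each $i\leq d$, join the $i$th half-edges of the former to the corresponding half-edges of the latter by a permutation $\pi_i$.

Let $\pi_1$ be the identity and $\pi_2$ a fixed $j$-cycle, and let the other permutations be arbitrary. The result is connected, and its numbering is determined by the choice of one half-edge. By Euler's formula its genus $h$ satisfies $2h\leq(d-2)j+1$. For large $g$ and $j=\lfloor(2g-1)/(d-2)\rfloor$ we obtain
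$$
\sum_{h\leq g}\kappa_h(2j)\geq\frac{c_w^{2j}\,(j!)^{d-2}}{2jd}\geq c^g(2g)!.
$$
By (\ref{crude}), $\kappa_g(2j+6(g-h))\geq c^{g}\kappa_h(2j)$ for each $h\leq g$. So $\kappa_g(n)\geq c^g(2g)!$ for some $n\leq10g$, and $e_g(s)\geq c(s)^g(2g)!$ for large $g$. No $e_g$ vanishes identically, so the bound extends to all $g\geq1$ after decreasing $c(s)$. $\Box$

\begin{thebibliography}{99}

\bibitem{AH} M. O. Albertson and J. P. Hutchinson, \emph{On the independence ratio of a graph}, J. Graph Theory \textbf{2} (1978), 1--8.

\bibitem{ADJ} J. Ambj{\o}rn, B. Durhuus and T. Jonsson, \emph{Quantum Geometry: A Statistical Field Theory Approach}, Cambridge University Press, 1997.

\bibitem{AFGLV} T. Azeyanagi, F. Ferrari, P. Gregori, L. Leduc and G. Valette, \emph{More on the new large $D$ limit of matrix models}, arXiv:1710.07263.

\bibitem{BC} E. A. Bender and E. R. Canfield, \emph{The asymptotic number of rooted maps on a surface}, J. Combin. Theory Ser. A \textbf{43} (1986), 244--257.

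\bibitem{CMS} G. Chapuy, M. Marcus and G. Schaeffer, \emph{A bijection for rooted maps on orientable surfaces}, SIAM J. Discrete Math. \textbf{23} (2009), 1587--1611.

\bibitem{Da} F. David, \emph{Conformal field theories coupled to 2-D gravity in the conformal gauge}, Mod. Phys. Lett. A \textbf{3} (1988), 1651--1656.

\bibitem{DK} J. Distler and H. Kawai, \emph{Conformal field theory and 2D quantum gravity}, Nucl. Phys. B \textbf{321} (1989), 509--527.

\bibitem{DHL} M. Duits, N. Hayford and S.-Y. Lee, \emph{The Ising model coupled to 2D gravity: critical partition function}, arXiv:2606.27125.

\bibitem{DFJ} B. Durhuus, J. Fr\"ohlich and T. Jonsson, \emph{Critical behaviour in a model of planar random surfaces}, Nucl. Phys. B \textbf{240} (1984), 453--480.

\bibitem{EK} T. Eguchi and H. Kawai, \emph{Planar random surfaces on the lattice}, Phys. Lett. B \textbf{114} (1982), 247--250.

\bibitem{Ep} D. Eppstein, \emph{Dynamic generators of topologically embedded graphs}, Proc. 14th ACM--SIAM Symposium on Discrete Algorithms (2003), 599--608.

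\bibitem{Er} N. M. Ercolani, \emph{Caustics, counting maps and semi-classical asymptotics}, Nonlinearity \textbf{24} (2011), 481--526.

\bibitem{EO} B. Eynard and N. Orantin, \emph{Invariants of algebraic curves and topological expansion}, Commun. Number Theory Phys. \textbf{1} (2007), 347--452.

\bibitem{Fi} H. Finner, \emph{A generalization of H\"older's inequality and some probability inequalities}, Ann. Probab. \textbf{20} (1992), 1893--1901.

\bibitem{GLM} S. Garoufalidis, T. T. Q. L\^e and M. Mari\~no, \emph{Analyticity of the free energy of a closed 3-manifold}, SIGMA \textbf{4} (2008), 080.

\bibitem{HZ} J. Harer and D. Zagier, \emph{The Euler characteristic of the moduli space of curves}, Invent. Math. \textbf{85} (1986), 457--485.

\bibitem{Hu} J. P. Hutchinson, \emph{On short noncontractible cycles in embedded graphs}, SIAM J. Discrete Math. \textbf{1} (1988), 185--192.

\bibitem{JM} S. Jain and S. D. Mathur, \emph{World-sheet geometry and baby universes in 2-D quantum gravity}, arXiv:hep-th/9204017.

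\bibitem{JK} J. Jurkiewicz and A. Krzywicki, \emph{Branched polymers with loops}, arXiv:hep-th/9610052.

\bibitem{KPZ} V. G. Knizhnik, A. M. Polyakov and A. B. Zamolodchikov, \emph{Fractal structure of 2D quantum gravity}, Mod. Phys. Lett. A \textbf{3} (1988), 819--826.

\bibitem{MS} E. Maurel-Segala, \emph{High order expansion of matrix models and enumeration of maps}, arXiv:math/0608192.

\bibitem{PS} F. Parraud and K. Schnelli, \emph{The free energy of matrix models}, arXiv:2310.12948.

\bibitem{Sh} S. H. Shenker, \emph{The strength of nonperturbative effects in string theory}, in Random Surfaces and Quantum Gravity (Carg\`ese, 1990), Plenum, 1991, 191--200.

\bibitem{Sz} B. Szegedy, \emph{Edge coloring models and reflection positivity}, J. Amer. Math. Soc. \textbf{20} (2007), 969--988.

\bibitem{Tu} W. T. Tutte, \emph{A census of planar maps}, Canad. J. Math. \textbf{15} (1963), 249--271.

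\end{thebibliography}

\end{document}
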